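\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{org}{Organization}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title[A soul theorem for collapsing manifolds]{A homotopy soul theorem for collapsing manifolds with a lower curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let Riemannian manifolds with a uniform lower sectional curvature bound collapse to an Alexandrov space.
We prove that the small balls lying over any point of the limit are Poincar\'e complexes, and that the inclusions of their boundaries have homology spheres as homotopy fibers.
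There is no restriction on the dimension or on the singularities of the limit.
Applications include the existence of such a ball of definite radius around every point of a manifold with curvature $\ge-1$, and a soul theorem, up to homotopy, for almost nonnegatively curved manifolds with convex boundary.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A basic problem of collapsing theory is to describe the part of a collapsed manifold that lies over a singular point of the limit space.
Under a two-sided sectional curvature bound, every point has a neighborhood of definite size that is a disk bundle over an infranilmanifold \cite{CFG}.
Under a lower bound alone, the limit is an Alexandrov space, and the homotopy type of the fibers can change along its extremal subsets (see \cite{PP}, \cite{Per2}).
Fujioka \cite{F} showed that the part lying over a compact extremal subset without nonregular points is a fiber bundle over it.
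This leaves open what the singular fibers are.

Let us recall what is known about a small ball $B$ lying over an arbitrary point of the limit.
Its Betti numbers are bounded \cite{G}, and its fundamental group is virtually nilpotent \cite{KPT}.
Kapovitch \cite{K} bounded its homotopy dimension by the codimension of the collapse.
The soul theorem \cite{CG} suggests that $B$ should be a disk bundle over a closed manifold.
Descriptions of this kind were obtained by Shioya and Yamaguchi \cite{SY} in dimension three and by Yamaguchi \cite{Y} in dimension four.
They rescale $B$ to a nonnegatively curved Alexandrov space and then use low-dimensional classifications.
In higher dimensions, the rescaled manifolds may collapse again, with further singular fibers at many different scales.

We prove the homotopy version of the expected description in all dimensions.
A \textit{Poincar\'e complex of dimension $d$} is a connected space $B$ of the homotopy type of a finite complex, with an infinite cyclic local system $\cO$ and a class $\mu\in H_d(B;\cO)$, such that
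\[\cap\,\mu:H^j(B;\cL)\to H_{d-j}(B;\cL\otimes\cO)\]
is an isomorphism for all $j$ and all local systems $\cL$ (see \cite{W}).
Our main result is the following:

\begin{thm}\label{thm:main}
Let complete Riemannian $n$-manifolds $(M_i,p_i)$ with $\sec\ge\kappa$ converge to an Alexandrov space $(X,p)$ of positive dimension.
For every sufficiently small $r>0$ and all large $i$, the ball $B_i=\bar B(p_i,r)$ has the following properties.
\begin{enumerate}
\item $B_i$ is a Poincar\'e complex of some dimension $d<n$.
\item The homotopy fiber of $\partial B_i\to B_i$ has the integral homology of $S^{n-d-1}$.
\end{enumerate}
\end{thm}

We do not prove that $B_i$ is homeomorphic to a disk bundle, or that it has the homotopy type of a closed manifold.

As applications, we obtain two statements in which no limit space appears.

\begin{thm}\label{thm:unif}
There exists $r(n)>0$ such that, for every point $p$ of a complete Riemannian $n$-manifold with $\sec\ge-1$, some ball $\bar B(p,r)$ with $r(n)\le r\le1$ is a Poincar\'e complex.
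\end{thm}

\begin{thm}\label{thm:bdry}
There exists $\varepsilon(n)>0$ such that every compact connected Riemannian $n$-manifold with convex boundary and $\sec\cdot\diam^2\ge-\varepsilon(n)$ is a Poincar\'e complex.
\end{thm}

For example, Theorem \ref{thm:bdry} excludes every manifold homotopy equivalent to $S^a\vee S^b$, $a,b\ge2$, although such a manifold is simply connected and has total Betti number three.
Theorem \ref{thm:main} fails under a Ricci curvature bound, as is shown by the Ricci-flat resolutions of $\mathbb C^2/\Z_3$, which are homotopy equivalent to $S^2\vee S^2$.
It also fails for Alexandrov spaces $M_i$: take the product of $\R$ and a shrinking suspension of $\mathbb CP^2$.

Here is the idea of the proof.
A limit space inherits homology groups from the approximating manifolds (compare the sheaves proposed by Alesker \cite{A}).
We call a point of a convex subset \textit{regular} if these groups satisfy Poincar\'e duality near it.
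For the convex sets that occur in the soul construction, the nonregular points turn out to form an extremal subset whose distance function is concave and whose removal does not change homology.
It is only a part of the boundary, and it depends on the sequence $M_i$.
Moving away from this part alone produces a soul that carries the whole topology of $B_i$.

The local information needed for this is a statement about convex subcones of tangent cones (Theorem \ref{thm:cone}).
We prove it by applying the same soul construction to a rescaling of a maximal counterexample.
The use of rescaling goes back to \cite{SY} and \cite{Y}, and the use of polar sets to Gromoll and Grove \cite{GG}.

\begin{org}
In \S\ref{sec:pre}, we review Alexandrov spaces and extremal subsets, and define the homology of limit spaces.
In \S\ref{sec:ret}, we introduce retracts and study their convergence.
In \S\ref{sec:reg}, we study their regular points.
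In \S\ref{sec:proof}, we prove Theorems \ref{thm:cone} and \ref{thm:main}.
In \S\ref{sec:appl}, we prove Theorems \ref{thm:unif} and \ref{thm:bdry}.
\end{org}

\section{Preliminaries}\label{sec:pre}

\subsection{Alexandrov spaces}\label{sec:alex}

Our references are \cite{BGP}, \cite{AKP} and \cite{Pet}.

\textit{Short} means $1$-Lipschitz.
A subset is \textit{convex} if any two of its points are joined by a shortest path contained in it.
For a Euclidean cone $K$ with vertex $o$, we identify the link with the unit sphere and put $\langle x,y\rangle=|x||y|\cos\angle xoy$.
The Busemann function of a ray is $b_\gamma=\lim_{t\to\infty}(t-|\gamma(t)\,\cdot|)$.
It is convex if the curvature is nonnegative.

We write $K\preceq K'$ if there is a noncontracting map from the link of $K$ to that of $K'$.
A noncontracting self-map of a compact metric space is a surjective isometry.
Hence $\preceq$ is a closed partial order on isometry classes of cones.
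Let $Y$ be nonnegatively curved, with asymptotic cone $Y_\infty$, and let $y\in Y$.
There are noncontracting maps $Y_\infty\to Y\to T_yY$ that preserve the distance to the base points.
Consequently,
\begin{equation}\label{eq:order}
\text{if }K\preceq Y_\infty\text{ and }Y\not\cong K,\text{ then }K\preceq T_yY\text{ and }T_yY\not\cong K.
\end{equation}

The gradient curves $\alpha$ of a locally Lipschitz $\lambda$-concave function $f$ are characterized among locally Lipschitz curves by
\begin{equation}\label{eq:evi}
\frac d{dt}\frac{|z\alpha(t)|^2}2\le f(\alpha(t))-f(z)+\frac\lambda2|z\alpha(t)|^2
\end{equation}
for all nearby $z$ and almost all $t$ (\cite[Chap.\ 16]{AKP}).
Gradient flows are stable under Gromov--Hausdorff convergence.
The flow of a concave function is short, and it converges to a retraction onto the maximum set if that set is nonempty.

We also use the isotopy lemma for distance functions on Riemannian manifolds.
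Recall that the absence of critical points on a compact set persists in all sufficiently close spaces with a common lower curvature bound.

\subsection{Extremal subsets}\label{sec:ext}

We refer to \cite{PP}, \cite[\S4]{Pet} and \cite{F}.

A closed subset $\Gamma$ of an Alexandrov space $C$ is \textit{extremal} if, for $x\notin\Gamma$, every local minimum point of $\dist_x|_\Gamma$ is a critical point of $\dist_x$.
We need the following facts about an extremal subset $\Gamma\neq C$ and $s\in\Gamma$.
\begin{itemize}
\item $T_s\Gamma\neq T_sC$ (see \cite[3.7]{F}).
\item A shortest path with an interior point in $\Gamma$ lies in $\Gamma$.
\item If $C$ is nonnegatively curved, the gradient exponential map $T_sC\to C$ is short, is a left inverse of $\log_s$, and maps $T_s\Gamma$ into $\Gamma$.
\item The cone over an extremal subset $F$ of a link is extremal if $F$ has at least two points, or if $F$ is one point and the link lies within $\pi/2$ of it.
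\end{itemize}

For any closed set $\Gamma$, let $T_s\Gamma\subset T_sC$ be the limit of its blow-ups along an ultrafilter.
We call $(s,v)$ a \textit{foot} of $\Gamma$ if $v$ is the initial direction at $s$ of a shortest path from $\Gamma$ to a point outside $\Gamma$.
The next lemma isolates the argument for Perelman's theorem on the distance to the boundary (\cite{Per1}, \cite[3.3.1]{Pet}).

\begin{lem}\label{lem:foot}
Let $C$ be nonnegatively curved and let $\Gamma\subset C$ be nonempty and closed.
Suppose that every foot $(s,v)$ satisfies
\begin{equation}\label{eq:foot}
\dist(\cdot,T_s\Gamma)\le\langle v,\cdot\rangle\quad\text{on }T_sC.
\end{equation}
Then $\Gamma$ is extremal and $\dist_\Gamma$ is concave.
\end{lem}

\begin{proof}
A local minimum point $s$ of $\dist_x|_\Gamma$, together with a direction $v$ to $x$, is a foot.
By \eqref{eq:foot} we have $\langle v,\cdot\rangle\ge0$, so $s$ is critical.
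If $s$ is a nearest point to $x$, then
\[\dist_\Gamma(y)\le\dist(\log_sy,T_s\Gamma)\le\langle v,\log_sy\rangle\le\frac{|sy|^2+|sx|^2-|xy|^2}{2|sx|},\]
with equality at $y=x$.
The right-hand side is concave along shortest paths through $x$.
\end{proof}

\subsection{Homology of limit spaces}\label{sec:hom}

Fix $n$.
A \textit{model} is a family of complete pointed Riemannian $n$-manifolds $M_i$, indexed by a countable set with a nonprincipal ultrafilter, such that $\sec M_i\ge-\varepsilon_i$ and $\varepsilon_i\to0$.
Limits and the words ``almost all'' refer to the ultrafilter, and $\prod$ denotes the ultraproduct.
The limit $Y$ is a nonnegatively curved Alexandrov space, and we denote the model by $Y$ as well.

The limit of a sequence of pointed models $Y_k$ is a model: use the manifolds $M_{k,i}$ and the iterated ultrafilter.
In particular, $T_yY$ and $Y_\infty$ are models.

The \textit{support} of a uniformly bounded family of singular chains $c_i$ in $M_i$ is the limit of their supports.
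It is a compact subset of $Y$.
For any $P\subset Y$, the families supported in $P$, modulo equality for almost all $i$, form a chain complex.
We call its elements \textit{chains in $P$} and denote its homology by $h_*(P)$.
Relative groups are defined by the quotient complex, and for a compact set $Q\subset C$ we put
\[h_*(C|Q):=h_*(C,C\setminus Q).\]
Choosing $Q_i\subset M_i$ converging to $Q$, we also put
\[H^*(Q):=\varinjlim_{\varepsilon\to0}\prod H^*(U_\varepsilon(Q_i)),\]
where $U_\varepsilon$ denotes the open $\varepsilon$-neighborhood.
The coefficients are arbitrary families $\cL=(\cL_i)$ of local systems, defined on neighborhoods of fixed size of the sets concerned.
An assertion in which they are omitted is made for all coefficients.

Any chain can be subdivided so that its mesh tends to zero.
Therefore excision and the Mayer--Vietoris sequence hold for relatively open subsets.
As functors of $Q$, both $h_*(C|Q)$ and $H^*(Q)$ have Mayer--Vietoris sequences, and they take decreasing intersections to direct limits.
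They vanish in degrees $>n+1$.
The usual formula defines a cap product $H^j(Q)\otimes h_d(C|Q)\to h_{d-j}(C|Q)$.
Since balls in $M_i$ are connected, a nonzero element of $H^0(Q)$ is nonzero at every point when $Q$ is connected.

\begin{dfn}\label{dfn:reg}
Let $C\subset Y$ be closed and $s\in C$.
A class $\mu\in h_d(C|s;\cO)$, with $\cO$ infinite cyclic, is \textit{fundamental} if $\cap\,\mu:H^*(s;\cL)\to h_{d-*}(C|s;\cL\otimes\cO)$ is an isomorphism for all $\cL$.
The point $s$ is
\begin{itemize}
\item \textit{null} if $h_*(C|s)=0$;
\item \textit{Poincar\'e of degree $d$} if it has a fundamental class of degree $d$;
\item \textit{regular} if, for some compact neighborhood $Q$ of $s$ in $C$, a class in $h_d(C|Q;\cO)$ is fundamental at all points of $Q$.
\end{itemize}
\end{dfn}

The regular set is open, and the degree is locally constant on it.
The following is modeled on the theory of homology manifolds (cf.\ \cite{B}).

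\begin{lem}\label{lem:ltg}
Let $Q\subset C$ be compact.
\begin{enumerate}
\item If all points of $Q$ are regular of degree $d$, then some $\mu\in h_d(C|Q;\cO)$ is fundamental at all of them, and $\cap\,\mu:H^*(Q;\cL)\to h_{d-*}(C|Q;\cL\otimes\cO)$ is an isomorphism.
\item If $h_j(C|s)=0$ for all $j>d$ and $s\in Q$, then $h_j(C|Q)=0$ for $j>d$, and a class in $h_d(C|Q)$ that vanishes at every point is zero.
\item If $U\subset C$ is open and a closed subset $\Gamma$ of $U$ consists of null points, then $h_*(U\setminus\Gamma)\cong h_*(U)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose first that $\mu$ is given and that $\cap\,\mu$ is bijective in cohomological degrees $<j$ on all compact subsets of $Q$.
Consider a nonzero element of the kernel in degree $j$.
By Zorn's lemma, there is a minimal compact set on which it remains nonzero.
This set is not a point, so it is the union of two proper compact subsets, and the Mayer--Vietoris sequences give a contradiction.
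The same argument, applied to an element outside the image, then proves surjectivity.

It follows that two such pairs $(\cO,\mu)$ and $(\cO',\mu')$ satisfy $\mu'=u\cap\mu$ for a unique homomorphism $u:\cO\to\cO'$, which is invertible by symmetry.
So pairs over $Q_1$ and $Q_2$ can be glued: first glue the local systems by $u$, and then use the Mayer--Vietoris sequence.
This proves existence.

(2) follows by the same minimality argument and downward induction on $j$.

(3) By (2), $h_*(C\setminus Q_2,C\setminus Q_1)=0$ for all compact $Q_2\subset Q_1\subset\Gamma$.
Given a relative cycle of $(U,U\setminus\Gamma)$, let $Q_1$ be a compact neighborhood in $\Gamma$ of the part of its support in $\Gamma$.
Let $Q_2$ be the frontier of $Q_1$ in $\Gamma$, and apply excision.
\end{proof}

\section{Retracts}\label{sec:ret}

\subsection{Definition and flows}

A \textit{deformation} of $P\subset Y$ is a family of homotopies $H_i:U_i\times[0,1]\to M_i$ starting from the inclusions of open sets $U_i\subset M_i$.
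We require that whenever $x_i\to x\in P$, we have $x_i\in U_i$ for almost all $i$, and the tracks of the $x_i$ are uniformly bounded.
The tracks of the deformation in $Y$ are formed by the limits of the points $H_i(x_i,t_i)$.
Deformations act on $h_*$ and $H^*$ as homotopies ordinarily do.
A continuous family of maps $\Phi_t:P\to Y$ is \textit{realized} by the deformation if $H_i(x_i,t_i)\to\Phi_t(x)$ whenever $x_i\to x$ and $t_i\to t$.

\begin{dfn}\label{dfn:ret}
A nonempty closed convex set $C\subset Y$ is a \textit{retract} if $Y$ has a deformation such that, for every choice of $t_i$, the maps $H_i(\cdot,t_i)$ converge to a short map fixing $C$ pointwise, and for $t_i=1$ this map has image $C$.
It is a \textit{local retract} if $U_\varepsilon(C)$ has such a deformation for some $\varepsilon>0$.
A \textit{retract cone} is a retract $Z$ in a model $K$ such that $K$ is a cone and $Z$ is a subcone.
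\end{dfn}

The letter $A$ will denote the link of $Z$; it is empty if $Z=\{o\}$.
Limits of retracts are retracts.
Tangent cones of local retracts and asymptotic cones of retracts are retract cones.

\begin{lem}\label{lem:flow}
Let $C$ be a local retract and $c\le\infty$.
Let $f$ be either $\min\{\dist_P,c\}$ for a closed set $P$, or $\min\{\inf_\gamma(-b_\gamma),c\}$ for a family of rays from one point.
Then the gradient flow of $f|_C$ in the Alexandrov space $C$ is realized by a deformation (of $C\setminus P$ in the first case).

If $f|_C$ is concave and attains its maximum (assumed positive in the first case), then the same holds for times in $[0,\infty]$, and the maximum set is a local retract.
In the second case it is a retract if $C$ is.
\end{lem}

\begin{proof}
Using distance functions, we lift $f$ to locally uniformly semiconcave functions on $M_i$.
Their flows realize the gradient flow $\Phi_t$ of $f$ in $Y$.

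Let $\Pi$ be the retraction onto $C$, and iterate $\Pi\circ\Phi_h$ on $C$.
Each step is realized by a deformation with tracks of diameter $O(h)$.
Since $\Pi$ does not increase the distance to any $z\in C$, every limit of the resulting curves as $h\to0$ lies in $C$ and satisfies \eqref{eq:evi} for nearby $z\in C$.
Hence these curves converge, locally uniformly, to the gradient curves of $f|_C$.
Now let $h_i\to0$ sufficiently slowly.
For the last assertions, let the total time also tend to infinity sufficiently slowly.
\end{proof}

\begin{lem}\label{lem:conical}
\begin{enumerate}
\item Let $C$ be a local retract, $s\in C$, and $Q_r=C\cap\bar B(s,r)$.
For small $r$, the set $Q_r$ deforms within itself to $s$, and $H^*(Q_r)\cong H^*(s)$ and $h_*(C|Q_r)\cong h_*(C|s)$.
For large $r$, the groups $h_*(Q_r)$ and $h_*(C|Q_r)$ are independent of $r$.
\item For a retract cone $Z$, the dilations of $Z\setminus o$ are realized by deformations.
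\item If a retract cone splits as $Z=\R\times Z_1$, then $Z_1$ is a retract cone.
A point $(t,z)$ is null, Poincar\'e or regular in $Z$ if and only if $z$ is so in $Z_1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For small or large $r$, the space $(r^{-1}C,s)$ is close to a cone.
On $Q_r\setminus Q_{r/10}$, the flow of $\dist_s$ increases the distance from $s$ at a definite rate, and the flow of the distance from $C\cap\partial B(s,2r)$ decreases it at a definite rate.
Apply Lemma \ref{lem:flow} and concatenate.

(2) In a cone these two flows are exactly radial.
Let the flow time depend on the point.

(3) The translations and the projection onto $Z_1$ are flows as in Lemma \ref{lem:flow}.
Thus the Mayer--Vietoris boundary map gives isomorphisms
\[h_{j+1}(Z|[a,b]\times Q)\cong h_j(Z_1|Q)\]
that commute with restrictions and, up to sign, with cap products.
\end{proof}

\subsection{Convergence}

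We say that a closed set $S\subset Y$ has the \textit{filling property at scale $\delta$} if the following holds.
Every chain in $U_\delta(S)$ with boundary in $S$ is homologous, keeping its boundary, to a chain in $S$, within the $3\delta$-neighborhood of its support.
A retract has this property at all scales, and a local retract has it at small scales.

\begin{lem}\label{lem:lim}
Let $S_k\subset Y_k$ converge to $S\subset Y$, and let $S_k$ have the filling property at all scales $\le1$.
\begin{enumerate}
\item Every absolute or relative cycle in $S$ is homologous, within its support, to a limit of such cycles in $S_k$.
The same holds for homologies.
If compact sets $Q_k\subset S_k$ converge to $Q$, and $Q_k^\varepsilon$ is the closed $\varepsilon$-neighborhood of $Q_k$ in $S_k$, then
\[h_*(S|Q)=\varinjlim_{\varepsilon\to0}\prod h_*(S_k|Q_k^\varepsilon),\qquad H^*(Q)=\varinjlim_{\varepsilon\to0}\prod H^*(Q_k^\varepsilon).\]
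\item If $s_k\to s$ and, for some fixed $r>0$, all points of $S_k\cap B(s_k,r)$ are regular of degree $d$, then so is $s$.
\item The vertex of a limit of retract cones $Z_k$ is null, or Poincar\'e of degree $d$, if and only if this holds for almost all $Z_k$.
A point $s$ of a local retract $C$ has either property if and only if the vertex of $T_sC$ does.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A chain in $S$ is a sequence of chains in $Y_k$ at distance $o(1)$ from $S_k$.
Apply the filling property first to the boundary and then to the chain.
This proves the assertions about homology.

For cohomology, consider lifts to the manifolds $M_{k,i}$ of the pairs
\[\bigl(U_\varepsilon(Q_k),\ U_\varepsilon(Q_k)\cap U_\delta(S_k)\bigr),\qquad\delta\ll\varepsilon\ll1.\]
The same procedure shows that multiplying $\varepsilon$ and $\delta$ by $100$ induces the zero map on relative homology, with all local coefficients.
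In particular, this holds over the group ring of each component of the largest set considered.
A composite of $n+2$ homologically trivial maps of nonnegatively graded free complexes is null-homotopic in degrees $\le n+1$.
Hence the relative cohomology vanishes in the direct limit, as required.

(2) By the formula for $H^1(\,\cdot\,;\Z_2)$, the local systems $\cO_k$ given by Lemma \ref{lem:ltg}(1) extend to ambient balls of a fixed smaller radius.
The duality isomorphisms then pass to the limit by (1).

(3) This follows from (1) and Lemma \ref{lem:conical}.
Note that a map of ultraproducts is bijective if and only if almost all its factors are, and that the coefficients may depend on $k$.
\end{proof}

\subsection{Polar cones}

For a subcone $Z\subset K$, put
\[Z^*:=\{x\in K\mid\langle x,z\rangle\le0\text{ for all }z\in Z\}.\]
The function $\langle v,\cdot\rangle$ is the Busemann function of the ray through a unit vector $v$.
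So $Z^*$ and $Z^{**}\supset Z$ are retract cones by Lemma \ref{lem:flow}.

\begin{lem}\label{lem:polar}
For a retract cone $Z$, the pair $(Z^{**},Z^{**}\setminus o)$ deforms onto $(Z,Z\setminus o)$ through short maps fixing $Z$.
\end{lem}

\begin{proof}
Compose the deformation onto $Z$ with the retraction onto $Z^{**}$.
Suppose that one of the resulting short maps sends $x\in Z^{**}$ to $o$.
Then $|z|\le|xz|$ for all $z\in Z$.
Letting $z$ go to infinity along rays, we get $x\in Z^*$, and hence $x=o$.
\end{proof}

We next represent the groups of a cone $Z=Z^{**}$ by finite complexes.
First observe that $\dist_A$ has no critical points in $\{0<\dist_A<1/2\}\subset K$.
Indeed, let $x=t\xi$, where $|\xi|=1$.
One of the two radial directions increases $\dist_A$, unless $t=\cos\angle(\xi,A)$.
In that case $\xi\notin Z^{**}$, so some unit vector $w\in Z^*$ makes an acute angle with $\xi$.
Since $\angle(w,A)\ge\pi/2$, comparison in the link shows that moving toward $w$ increases $\dist_A$.

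Choose finitely many $v_j\in A$ and $0<r_j<1$ such that the balls $B(v_j,r_j/1000)$ cover $A$.
We take $r_j$ so small that Lemma \ref{lem:conical}(1) applies to $\bar B(v_j,r_j)\subset K$, that $\dist_{v_j}$ has no critical point there except $v_j$, and that $r_j<\diam A$ if $\diam A>0$.

Let $M$ be a complete Riemannian manifold with $\sec\ge-\theta$, and let $f$ be a $\theta$-approximation from $B(o,10)\subset K$ to $B(f(o),10)\subset M$.
For $1/200\le\lambda\le1/10$, consider the diagram of inclusions
\begin{equation}\label{eq:diag}
W_j=B(f(v_j),\lambda r_j)\ \subset\ V=U_\lambda(f(A))\ \subset\ B=B(f(o),2+\lambda).
\end{equation}

\begin{lem}\label{lem:diag}
Suppose that $\theta$ is small enough, depending on the above choices.
\begin{enumerate}
\item Up to homotopy equivalence, \eqref{eq:diag} is a diagram of finite complexes that does not depend on $\lambda$.
It does not change if $f$ is moved by $O(\theta)$ or the metric is scaled by $1+O(\theta)$.
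\item Let $Z'\subset K'$ be a retract cone.
Let $f_i$ be such approximations into the manifolds of the model $K'$.
Suppose that $f_i(o)\to o$ and that $\lim f_i(A)$ is $\theta$-close to the link $A'$ of $Z'$.
Then
\[h_*(Z'\setminus o)\cong\prod H_*(V_i),\quad h_*(Z'|o)\cong\prod H_*(B_i,V_i),\quad H^*(o)\cong\prod H^*(B_i),\]
compatibly with cap products.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By the isotopy lemma, the sets have finite homotopy type, and the inclusions obtained by increasing $\lambda$ are homotopy equivalences.
The diagrams for two nearby choices are interleaved, so they are equivalent.

(2) Put $\lambda=1/100$, and let $G=Z'\cap\{1-2\lambda\le|x|\le1+2\lambda\}$.
The retraction onto $Z'$ does not increase the distance to $A'$.
Together with inclusions, it gives maps
\[h_*(A')\to\prod H_*(V_i(\lambda))\to h_*(G)\to\prod H_*(V_i(3\lambda)).\]
Both composites of two consecutive maps are isomorphisms, by (1) and Lemma \ref{lem:conical}(2).
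This proves the first formula.
The same argument applies to the balls, and the five lemma then applies to the pairs.
\end{proof}

\section{Regular points of retracts}\label{sec:reg}

Let $Z$ be a retract cone.
A set $P\subset Z\setminus o$ \textit{carries} $Z\setminus o$ if $h_*(P;\Z_2)\to h_*(Z\setminus o;\Z_2)$ is onto.
We call $Z$ \textit{concentrated} if a single point carries $Z\setminus o$.

\begin{dfn}\label{dfn:good}
A retract cone is \textit{good} if all its points are regular, or if it is concentrated and its vertex is null.
\end{dfn}

In Euclidean space, these two cases are the linear subspaces and the remaining convex cones.
Theorem \ref{thm:main} will follow from the case $Z=\{o\}$ of the next statement.

\begin{thm}\label{thm:cone}
Every retract cone is good.
\end{thm}

The proof is completed in \S\ref{sec:proof}.
We begin with cones that are regular away from the vertex.

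\begin{lem}\label{lem:closed}
Let $Z$ be a retract cone such that all points of $Z\setminus o$ are regular.
\begin{enumerate}
\item The complement of a ray from $o$ in $Z$ does not carry $Z\setminus o$.
\item If $o$ is Poincar\'e, then it is regular.
\end{enumerate}
\end{lem}

\begin{proof}
If $Z$ is a point, the lemma is trivial.
If $Z$ is a line, (1) holds in degree zero and (2) follows from Lemma \ref{lem:conical}(3).
So assume that $Z\setminus o$ is nonempty and connected, with degree $D$.

(1) Use $\Z_2$ coefficients.
Let $\alpha\in h_{D-1}(Z\setminus o)$ be the outer part of the boundary of the fundamental class in $h_D(Z\setminus o|A)$.
Suppose that $\alpha$ is homologous to a cycle missing the ray through $a\in A$.
Choose $r<1<R$ such that this homology takes place in $\{r<|x|<R\}$.
Add the homology to a fundamental chain along $\{r\le|x|\le1\}$.
The result is a class in $h_D(Z|I)$, where $I=[ra,Ra]$, that is nonzero at $ra$ and zero at $Ra$.
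This contradicts $h_D(Z|I)\cong H^0(I)$.
In particular, $\alpha\neq0$.

(2) Let $\mu\in h_d(Z|o;\cO)$ be fundamental.
By Lemmas \ref{lem:polar} and \ref{lem:diag}, the pair $(Z,Z\setminus o)$ is represented by finite pairs $(B_i,V_i)$.
For almost all $i$, the map $\cap\,\mu_i:H^*(B_i)\to H_{d-*}(B_i,V_i)$ is an isomorphism for all local systems.
Dualizing the corresponding equivalence of finite free complexes gives $H^*(B_i,V_i)\cong H_{d-*}(B_i)$.
By the five lemma, $\partial\mu_i$ induces duality on $V_i$ for all local systems restricted from $B_i$.

Since $\alpha\ne0$, we get $D\le d$.
Moreover, $\partial\mu$ is nonzero modulo every family of primes $p=(p_i)$.
Extend $\mu$ over a large ball by Lemma \ref{lem:conical}.
Its image in $h_d(Z|A;\cO/p)$ determines $\partial\mu$ modulo $p$, and so it is nonzero.
By Lemma \ref{lem:ltg}(1), it follows that $d=D$ and that $\mu=u\cap\mu'$ along $A$, where $\mu'$ is fundamental and $u$ is divisible by no prime.
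Thus $u$ is an isomorphism of local systems, and $\mu$ is fundamental along $A$.
The same applies to spheres of all radii.
\end{proof}

We say that $C\subset Y$ has \textit{index} $\ge m$ if $Y=\R^m\times Y'$ and $C\subset\{0\}\times Y'$.
The index is at most $n$.
For the rest of this section, we assume that
\begin{equation}\label{eq:ind}
\text{all retract cones of index $>m$ are good.}
\end{equation}

\begin{prop}\label{prop:str}
Let $C$ be a local retract of index $\ge m$.
Suppose that either
\begin{enumerate}
\item[(a)] $C$ is a retract cone and $U=C\setminus o$, or
\item[(b)] all tangent cones of $C$ are good and $U=C$.
\end{enumerate}
Then every nonregular point of $U$ is null.
If the closure $\Gamma$ of the set of these points is nonempty, then it satisfies \eqref{eq:foot} at every foot.
Hence $\Gamma$ is extremal and $\dist_\Gamma$ is concave on $C$.
\end{prop}

\begin{proof}
We use induction on $e=\dim C$, proving (a) before (b).
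Assertion (a) in dimension $e$ has the following consequence.

\begin{quote}
$(*)_e$\quad Let $Z$ be a good cone of dimension $e$ and index $\ge m$ with null vertex.
Let $N$ be its nonregular set, and suppose that $\langle v,\cdot\rangle\le0$ on $N$ for some $v\in A$.
Then $\dist_N\le\langle v,\cdot\rangle$ on $Z$.
\end{quote}

Indeed, if $N\ne\{o\}$, this is \eqref{eq:foot} at the foot $(o,v)$.
If $N=\{o\}$, then $Z$ is a ray by Lemma \ref{lem:closed}(1), because it is concentrated.

In case (a), every $s\in U$ has $T_sC=\R\times Z_1$, where $Z_1$ has index $>m$ and so is good.
Thus in both cases, for $s\in U$, either $s$ is null, or $s$ is Poincar\'e and all points of $T_sC$ are regular.
The second alternative holds whenever $T_sC$ is Euclidean, since a one-point cone is not null.
Let $D$ be the largest degree of a Poincar\'e point of $U$, and let $U_0$ be the set of Poincar\'e points of degree $D$.
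If $U$ consists of two open rays, we treat them separately.

\textit{Step 1: $U_0$ is open and consists of regular points.}
Let $s\in U_0$, and extend its fundamental class $\mu$ over a ball $\bar B(s,r)\subset U$.
Fix a family of primes $p$.
The set $P$ of points at which $\mu$ is nonzero modulo $p$ is closed and contains $s$.
Its points are not null, so they lie in $U_0$.

Suppose that $x\in B(s,r/2)\setminus P$.
Let $s'\in P$ be nearest to $x$, and let $v$ be a direction from $s'$ to $x$.
Modulo $p$, the class $\mu$ induces a class of degree $D$ on a large ball of $T_{s'}C$ that is nonzero at the vertex.
By Lemma \ref{lem:ltg}(1), it is also nonzero at $v$.
On the other hand, $\mu$ vanishes modulo $p$ along every compact subset of $B(x,|xs'|)$, by Lemma \ref{lem:ltg}(2).
So the induced class vanishes at $v$, a contradiction.

Thus $B(s,r/2)\subset P$ for every $p$.
As in the proof of Lemma \ref{lem:closed}(2), $\mu$ is fundamental at all points of this ball.

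\textit{Step 2: the set $\Gamma'=U\setminus U_0$.}
Let $s\in\Gamma'$.
By Lemma \ref{lem:lim}(2), the points of $T_sC\setminus T_s\Gamma'$ are regular of degree $D$.
If there is such a point, then $s$ is null.
Otherwise $T_sC$ would be regular of degree $D$ everywhere, which would give $s\in U_0$.

This applies to a foot $(s,v)$ of $\Gamma'$, since $\langle v,\cdot\rangle\le0$ on $T_s\Gamma'$.
In case (b), $(*)_e$ now gives \eqref{eq:foot}.
In case (a), $\Gamma'$ is invariant under dilations, so $v\in Z_1$, and \eqref{eq:foot} follows from $(*)_{e-1}$ applied to $Z_1$.
(If $e\le1$, then $\Gamma'$ is empty in case (a).)

As in Lemma \ref{lem:foot}, it follows that $\Gamma'$ is extremal in $C$ in case (b), and that $F=\Gamma'\cap A$ is extremal in the link $A$ of $C$ in case (a).
Hence $T_s\Gamma'\ne T_sC$ for all $s\in\Gamma'$, and all these points are null.
Thus $\Gamma'=\Gamma\cap U$.
This proves (b).
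In case (a), it remains to treat the vertex when $F\neq\emptyset$.

\textit{Step 3: in case (a), $\Gamma$ is extremal.}
By \S\ref{sec:ext}, we may assume that $F$ is one point.
By \eqref{eq:foot}, $A$ then has only one direction at this point, so $A$ is an arc ending there.
We must show that its length is at most $\pi/2$.

Suppose not.
Then $C$ is a flat sector with an angle in $(\pi/2,\pi]$.
Place it in the upper half-plane so that its regular edge $E$ is the nonnegative $x$-axis.
Let $G$ be the open sector, and use $\Z_2$ coefficients.
A small convex subset of $G$ is contracted to any of its points by the flow of the distance from a circle.
By the Mayer--Vietoris sequence, $h_*(z)\cong h_*(G)$ for every $z\in G$.
By Lemma \ref{lem:ltg}(3), $h_*(G)\cong h_*(C\setminus E)$.
The function $-x$ is the negative of a Busemann function.
Because of the angle, its flow preserves $C\setminus E$ and moves every compact subset of $C$ into $C\setminus E$.
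Therefore $h_*(z)\to h_*(C)$ is injective.

Now let $J$ be a vertical segment from a point $z\in G$ to $E\setminus o$.
Take a fundamental chain along $J$ with mesh tending to zero.
Slice it by the vertical line, and keep the part of the slice below $z$.
This is a $(D-1)$-chain in $J$ whose boundary is a cycle in $\{z\}$.
That cycle is the image of the fundamental class under the composite $h_D(C|z)\to h_{D-2}(z)$ of two Mayer--Vietoris boundary maps.
Translations near $z$ are flows of distance functions from segments, so these maps are isomorphisms, as in Lemma \ref{lem:conical}(3).
The cycle is therefore nonzero in $h_*(z)$ and zero in $h_*(C)$, a contradiction.

\textit{Step 4: feet at the vertex in case (a).}
Let $(o,v)$ be a foot, so that $\angle(v,F)\ge\pi/2$.
By Step 3, $A$ lies within $\pi/2$ of any such $v$.
Hence no point of $A$ is farther than $\pi/2$ from $F$, and every point of $F$ is a nearest point to $v$.
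Let $y\in A\setminus F$, and let $z\in F$ be nearest to $y$.
By \eqref{eq:foot} at $z$, there is only one direction at $z$ normal to $F$.
So $y$ lies on the shortest path from $z$ to $v$ in $A$, and
\[\dist_\Gamma(y)=\sin\angle(z,y)=\langle v,y\rangle.\qedhere\]
\end{proof}

\begin{cor}\label{cor:crit}
A retract cone $Z$ of index $\ge m$ is good in each of the following cases.
\begin{enumerate}
\item The vertex is null, and either $A$ is a point or the complement of some ray carries $Z\setminus o$.
\item The vertex is Poincar\'e, and either $A$ has at most one point or $Z$ is not concentrated.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\Gamma$ be as in Proposition \ref{prop:str}(a).
It is empty if $A$ has at most one point.
By Lemma \ref{lem:closed}, it suffices to show that $Z$ is concentrated when $\Gamma\ne\emptyset$.

Let $v$ be a maximum point of $\dist_\Gamma$ on $A$.
The ray through $v$ is a gradient curve of the concave homogeneous function $\dist_\Gamma$.
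By Lemma \ref{lem:ltg}(3), every class in $h_*(Z\setminus o)$ is represented in $Z\setminus\Gamma$.
The flow takes this cycle to infinity within a bounded distance of the ray.
A dilation then takes it into a small ball around $v$, which deforms to $v$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The soul construction}

\begin{prop}\label{prop:soul}
Assume \eqref{eq:ind}, and let $C$ be a retract of index $\ge m$.
Suppose that every local retract contained in $C$ with the same asymptotic cone as $C$ has only good tangent cones.
Then $C_\infty$ is good.
\end{prop}

\begin{proof}
Put $C_0=C$.
If $C_j$ has a nonempty nonregular set $\Gamma_j$, then $g_j=\dist_{\Gamma_j}$ is concave on $C_j$ by Proposition \ref{prop:str}.
If $g_j$ attains its maximum, let $C_{j+1}$ be the maximum set.
It is a local retract of smaller dimension.
A nonnegative concave function is nondecreasing along rays.
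Hence every nonempty superlevel set of $g_j$ has asymptotic cone $C_\infty$.
The process stops at some $C_l$.

Let $S$ be $C_l$, or a nonempty superlevel set $\{g_l\ge c\}$ with $c>0$.
Then $S$ has the filling property at all scales.
Indeed, retract a given chain into $C_0$.
Move it off $\Gamma_0$ by an arbitrarily small homology, using Lemma \ref{lem:ltg}(3).
Then flow it into $C_1$, and continue.
Apart from the small homologies, no step increases the distance to any point of $S$.

If $\Gamma_l$ is empty, then Lemma \ref{lem:lim}(2), applied to the blow-downs of $C_l$, shows that all points of $C_\infty$ are regular.

Otherwise $g_l$ has no maximum.
Let $Q_R$ be the closed ball of radius $R$ about a fixed point of $C$.
Take $R_0$ so large that the groups in Lemma \ref{lem:conical}(1) are constant for $R\ge R_0$.
Choose $c$ such that $S=\{g_l\ge c\}$ is nonempty and misses $Q_{R_0}$.
A class in $h_*(C|Q_R)$ is represented in $Q_{2R}$, which lies within $o(R)$ of $S$.
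For large $R$, the filling property shows that its image in $h_*(C|Q_{R_0})$ is zero.
Thus all these groups vanish, and the vertex of $C_\infty$ is null.

Next, every class in $h_*(Q_R;\Z_2)$, for large $R$, is represented in one fixed bounded subset of $S$.
The flow of $g_l$ takes this subset to infinity without increasing its diameter.
Stop the flow when the subset first reaches distance $R$ from the base point, and blow down.
We obtain a unit vector $v\in C_\infty$ such that $h_*(v;\Z_2)$ maps onto $h_*(C_\infty;\Z_2)\cong h_*(C_\infty\setminus o;\Z_2)$.
So $C_\infty$ is concentrated.
\end{proof}

\subsection{A maximal counterexample}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
Suppose that some retract cone is not good; we call such cones \textit{bad}.
Let $m$ be the largest index of a bad cone, so that \eqref{eq:ind} holds.
If some bad cone of index $m$ has a link of positive diameter, let $\tau>0$ be that diameter.
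Otherwise put $\tau=0$.
Let $\mathcal B$ be the class of bad cones $Z\subset K$ of index $m$ with $\diam A\ge\tau$, where $\diam\emptyset=0$.
Note that if a link in $\mathcal B$ has two points, then $\tau>0$.

\begin{clm}\label{clm:closed}
The class $\mathcal B$ is closed under limits and under $Z\mapsto Z^{**}$.
\end{clm}

\begin{proof}
Let $Z_k\in\mathcal B$ converge to $Z$, and suppose that $Z$ is good.
By Lemmas \ref{lem:conical} and \ref{lem:lim}, we have $h_*(Z\setminus o)=\prod h_*(Z_k\setminus o)$.

Suppose first that $Z$ is concentrated with null vertex.
Then for each $\varepsilon>0$, almost all $Z_k$ have null vertex and are carried by an $\varepsilon$-ball about a unit vector.
They are good by Corollary \ref{cor:crit}(1).

Suppose next that $Z$ is regular.
Then almost all $Z_k$ have Poincar\'e vertex.
By Corollary \ref{cor:crit}(2), they are concentrated and $\tau>0$.
Then $Z$ is concentrated and its link has two points, contrary to Lemma \ref{lem:closed}(1).

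Finally, let $Z\in\mathcal B$ and suppose that $Z^{**}$ is good.
If $Z^{**}$ is concentrated with null vertex, then so is $Z$, by Lemma \ref{lem:polar}.
If $Z^{**}$ is regular, then $Z=Z^{**}$ by Lemma \ref{lem:closed}(1), because $Z\setminus o$ carries $Z^{**}\setminus o$.
\end{proof}

Thus the isometry classes of the ambient cones in $\mathcal B$ form a compact set.
It has a maximal element for the closed order $\preceq$.
Fix $Z\subset K$ in $\mathcal B$ with $K$ maximal and $Z=Z^{**}$.
Let $(M_i,p_i)$ be the manifolds of this model, with $p_i\to o$.

The cone $K$ is not a point, since closed manifolds satisfy Poincar\'e duality.
Nor is it $\R^n$.
In that case, large balls of $M_i$ would be almost isometric to Euclidean domains (\cite[9.4]{BGP}), and we could replace $M_i$ by $\R^n$.
But a closed convex cone in $\R^n$ is either linear or has contractible link, and so it is good.

We now rescale.
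Choose $\theta$ as in Lemma \ref{lem:diag}, and then $0<\eta'\ll\eta\ll\theta$.
For each $i$, choose points $x_0=p_i,x_1,x_2,\dots$ such that
\[(2^jM_i,x_j)\text{ is $\eta'$-close to }(K,o),\qquad|x_jx_{j+1}|\le2^{-j}\eta.\]
Keep $x_j=p_i$ for as long as possible, and continue for as long as possible.
Since $M_i$ is smooth and $K\ne\R^n$, the sequence ends at some $j=J_i$.
Put $q_i=x_{J_i}$ and $\delta_i=2^{-J_i}$, so that $q_i\to o$ and $\delta_i\to0$.
Consider the model
\[(Y,q)=\lim(\delta_i^{-1}M_i,q_i).\]

We have $Y\not\cong K$.
Otherwise, for $\eta'$ small enough, $q$ would lie within $\eta/2$ of the maximal Euclidean factor of $K$.
This follows by compactness, since every other point has a tangent cone with a larger Euclidean factor.
A lift of a nearest point of this factor would then extend the sequence $x_j$.

For each unit vector $\xi\in K$, choose a shortest path $\gamma_{i,\xi}$ from $q_i$ to a lift of $100\xi$.
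For $\delta_i\le r\le1$, define
\[f_{i,r}:B(o,10)\to r^{-1}M_i,\qquad f_{i,r}(t\xi)=\gamma_{i,\xi}(rt).\]
By Toponogov's theorem, these maps are noncontracting up to errors that tend to zero with $i$, uniformly in $r$.
Their targets are as close to $K$ as we wish if $\eta$ is small.
Since noncontracting self-maps of a closed ball of $K$ are isometries, compactness shows that all $f_{i,r}$ are $\theta'$-approximations, where $\theta'\to0$ as $\eta\to0$.
We can change $r$ from $1$ to $\delta_i$ in finitely many small steps.
By Lemma \ref{lem:diag}(1), for almost all $i$,
\begin{equation}\label{eq:const}
\text{the diagrams \eqref{eq:diag} for $f_{i,r}$, $\delta_i\le r\le1$, are all homotopy equivalent.}
\end{equation}

In $Y$, the paths $\gamma_{i,\xi}$ converge to rays $\gamma_\xi$ from $q$.
All comparison angles between $\gamma_\xi$ and $\gamma_\zeta$ are at least $\angle(\xi,\zeta)$.
In particular, $K\preceq Y_\infty$.
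Put
\[C:=\{y\in Y\mid b_{\gamma_\xi}(y)\le0\text{ for all unit vectors }\xi\in Z^*\}.\]
This is a retract by Lemma \ref{lem:flow}.
It has index $\ge m$ by the splitting theorem, since $Z^*\supset\R^m$.
It contains $\gamma_a$ for every $a\in A$.
Hence the link of $C_\infty$ has diameter $\ge\tau$.

Let $C'\subset C$ be a local retract with asymptotic cone $C_\infty$, and let $s\in C'$.
Since $C_\infty\preceq T_sC'$, the cone $T_sC'\subset T_sY$ would belong to $\mathcal B$ if it were bad.
By \eqref{eq:order}, this would contradict the maximality of $K$.
Therefore Proposition \ref{prop:soul} shows that $C_\infty$ is good.

It remains to transfer this back to $Z$.
The manifolds of the model $Y_\infty$ are rescalings $r^{-1}M_i$ with $\delta_i\le r\le1$, so the maps $f_{i,r}$ approximate $Y_\infty$ by $K$.
The link of $C_\infty$ contains the image of $A$, and it makes angles $\ge\pi/2$ with the image of the link of $Z^*$.
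Since $Z=Z^{**}$, it is $\theta$-close to the image of $A$ when $\eta$ is small (and is empty if $A$ is).
By Lemma \ref{lem:diag}(2) and \eqref{eq:const}, the cones $Z$ and $C_\infty$ are thus described by the same diagrams $W_j\subset V\subset B$.

Suppose that $C_\infty$ is concentrated with null vertex.
Then the vertex of $Z$ is null.
Moreover, $H_*(W_j;\Z_2)\to H_*(V;\Z_2)$ is onto for some $j$, since the $W_j$ cover the link of $C_\infty$.
In the model $K$, the ball $W_j$ deforms to $v_j$.
Hence $Z$ is concentrated, and so it is good.

Suppose instead that $C_\infty$ is regular.
Then the vertex of $Z$ is Poincar\'e.
By Corollary \ref{cor:crit}(2), $Z$ is concentrated and $\diam A>0$.
So again some $H_*(W_j;\Z_2)\to H_*(V;\Z_2)$ is onto.
Retracting $W_j$ onto $C_\infty$, we see that $C_\infty\setminus o$ is carried by a ball of radius $r_j/5$ about a unit vector.
Since $r_j<\diam A$, this ball misses a ray of $C_\infty$, contrary to Lemma \ref{lem:closed}(1).

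Both cases are impossible, and the theorem is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $r$ be so small that $\dist_p$ has no critical points in $\bar B(p,2r)\setminus p$.
For large $i$, the ball $B_i$ is a compact topological manifold with nonempty boundary.
Suppose that infinitely many $B_i$ are not Poincar\'e complexes, and take an ultrafilter on these indices.
Let $r_i\to0$ so slowly that $(r_i^{-1}M_i,p_i)\to T_pX$ and that $\dist_{p_i}$ has no critical values in $[r_i,2r]$.

In this model, $\{o\}=(T_pX)^*$ is a retract cone.
Its vertex is not null, so it is Poincar\'e by Theorem \ref{thm:cone}.
By Lemma \ref{lem:diag} and the isotopy lemma, there are classes $\mu_i\in H_d(B_i;\cO_i)$ such that $\prod(\cap\,\mu_i)$ is an isomorphism for every family $(\cL_i)$.
Choosing $\cL_i$ for which $\cap\,\mu_i$ is not an isomorphism gives a contradiction.
Also $d<n$, because $\partial B_i\neq\emptyset$.
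This proves (1).

The Lefschetz dual of $\mu_i$ is a class of degree $n-d$ in the twisted cohomology of $(B_i,\partial B_i)$.
By the two dualities, cap product with it is an isomorphism
\[H_*(B_i,\partial B_i)\to H_{*-(n-d)}(B_i)\]
for all local coefficients.
Thus the Thom isomorphism holds for the universal cover of $B_i$ relative to its boundary.
Spivak's criterion \cite[\S4]{Sp} states that a map to a simply connected space satisfying the Thom isomorphism in degree $k$ has a homotopy fiber with the homology of $S^{k-1}$.
This proves (2).
\end{proof}

\section{Applications}\label{sec:appl}

\begin{proof}[Proof of Theorem \ref{thm:unif}]
Otherwise there are $(M_i,p_i)$ for which no ball $\bar B(p_i,r)$ with $1/i\le r\le1$ is a Poincar\'e complex.
Pass to a convergent subsequence.
If the limit is a point, then $\bar B(p_i,1)=M_i$ is a closed manifold for large $i$.
If not, Theorem \ref{thm:main} applies.
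Either case gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bdry}]
Otherwise, after scaling, there are manifolds $\Omega_i$ with nonempty convex boundary, $\sec\ge-1$ and $\diam\to0$ that are not Poincar\'e complexes.
By the Gauss equation, $\partial\Omega_i\times[0,10]$ also has $\sec\ge-1$.
Attach a copy of $\Omega_i$ to each end of this cylinder.
Along the seams, the sum of the second fundamental forms is nonnegative.
In this situation, the glued metric can be approximated in $C^0$ by smooth metrics with $\sec\ge-2$ (\cite{Ko}, \cite{Sc}).

Apply Theorem \ref{thm:main} to a convergent subsequence of these closed manifolds, with base points $p_i\in\Omega_i$.
For small fixed $r$ and large $i$, the balls about $p_i$ with radii in $[r/2,r]$ are Poincar\'e complexes, and their inclusions are homotopy equivalences.
They are interleaved with the sets $\Omega_i\cup(\partial\Omega_i\times[0,t])$.
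Hence they are homotopy equivalent to $\Omega_i$, a contradiction.
\end{proof}

Finally, manifolds collapsing to an interval have the structure of a double disk bundle at the level of Poincar\'e complexes.

\begin{cor}\label{cor:int}
Let closed $n$-manifolds $M_i$ with $\sec\ge\kappa$ converge to a nondegenerate compact interval.
For large $i$, the manifold $M_i$ is the union of two Poincar\'e complexes $B_i^\pm$ along a closed hypersurface $F_i$.
The homotopy fibers of both inclusions $F_i\to B_i^\pm$ have the homology of spheres.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} at the two endpoints.
By the isotopy lemma, the region between the two balls is a product of a hypersurface and an interval.
\end{proof}

\end{document}
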